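\documentclass[11pt, a4paper, oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Law}{Law}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Random walks with the same Poisson boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

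\begin{document}

\begin{abstract}
Stopping a random walk on a group at a suitable random time produces another
walk with the same Poisson boundary. We prove a converse: two probability
measures on a countable group have the same bounded harmonic functions if and
only if they are joined by a zigzag of four synchronizing stopping rules. The
number four is optimal. We also prove that two nondegenerate measures have
isomorphic Poisson boundaries, as nonsingular actions, if and only if they are
joined by four synchronizing discretizations. There is no moment or entropy
assumption.
\end{abstract}

\maketitle

Let $\mu$ be a probability measure on a countable group $G$, and let $H(\mu)$
be the space of bounded functions $h: G\to\R$ which are harmonic, i.e., satisfy
$h(g)=\sum_x h(gx)\mu(x)$. This space is encoded by the Poisson boundary of the
random walk with step distribution $\mu$, see~\cite{KV}. Very different
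measures can give rise to the same boundary, and one would like to describe all
of them. This problem is considered in~\cite{forghani12}, and stated as a
question by Forghani and Mallahi-Karai in~\cite{FM}. It has two versions. In
the terminology of~\cite{FK}, two boundaries are \emph{the same} when the
harmonic measures coincide, which amounts to $H(\mu_1)=H(\mu_2)$. They are
\emph{equivalent} when they can be realized on one $G$-space, with harmonic
measures in the same measure class.

There are classical operations on $\mu$ that do not change the boundary. One
can take a convex combination of convolution powers~\cite{kaimanovich}, or
split $\mu=\mu'+\mu''$ and form $\sum_{n\geq 0} (\mu'')^{*n}*\mu'$,
see~\cite{willis}. Both amount to stopping the walk at a random time. Forghani
and Kaimanovich showed that general randomized stopping times preserve the
boundary under a moment assumption, see~\cite{forghani15}. Some restriction is
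needed: Chawla and Frisch~\cite{CF} proved that, on a group with an ICC
quotient, every generating measure can be stopped so as to acquire new bounded
harmonic functions (see also~\cite{zhang} on the effect of stopping on the
boundary). In the other direction, there are analytic tests for the inclusion
$H(\mu_1)\subseteq H(\mu_2)$, see~\cite{derriennic, willis, HHS}, but they do
not say how to pass from one walk to the other. To our knowledge, no family of
operations was known to account for all coincidences between Poisson
boundaries.

We give such a family for each version of the problem. In
Section~\ref{sec:equal}, we single out the stopping rules that forget the time
at which they were started. We show that the equivalence relation they generate
is exactly the equality of Poisson boundaries, that four moves are always
enough, and that three are not. In Section~\ref{sec:equivalent}, we obtain the
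corresponding classification up to equivalence of boundaries, by allowing the
walk to be observed up to a random offset, as in the discretization procedure
of Furstenberg and Lyons--Sullivan~\cite{furstenberg, LS}. The analogous
question for Martin boundaries, also raised in~\cite{FM}, is not addressed
here.

Two known techniques enter the proofs. The walk in the middle of the zigzag is
a lacunary mixture of the kind introduced by Kaimanovich--Vershik~\cite{KV} and
Rosenblatt~\cite{rosenblatt}. To make two stopped distributions exactly equal,
we bring them close by a mean ergodic theorem, match their common part and
start again with the remainders, as Gouëzel does in~\cite{gouezel} to couple
measures along orbits (see also~\cite{AT} for shift-couplings of Markov
chains).

\section{Equal boundaries}
\label{sec:equal}

We view finite measures on $G$ as elements of $\ell^1(G)$, and write
convolution as a product. Its unit is denoted by $\delta$, and $\norm{\cdot}$
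is the $\ell^1$ or total variation norm. We set $\langle f,h\rangle=\sum_g
f(g)h(g)$, and we write $f\perp H$ if this vanishes for all $h\in H$.

Let $\xi=(\xi_n)_{n\geq 1}$ be independent with law $\mu$. A \emph{stopping
rule} for $\mu$ is an almost surely finite time $\tau=\tau(\xi,U)\geq 1$, where
$U$ is an auxiliary random variable independent of $\xi$, such that
$\{\tau\leq n\}$ only depends on $\xi_1,\dotsc,\xi_n$ and $U$. The law of
$\xi_1\dotsm\xi_\tau$ is denoted by $\mu_\tau$. The rule can be \emph{launched
at time $m$}, by applying it to $(\xi_{m+n})_{n\geq 1}$. Launch it at time
$T_0=m$, then again at the time $T_1$ when it stops, and so on, with
independent auxiliary variables. This cuts the increments after time $m$ into
independent identically distributed blocks, whose products have law $\mu_\tau$.
We call $(T_j)_{j\geq 0}$ the \emph{cutting sequence} started from $m$.
Conditionally on $\xi$, it is a Markov chain on $\N$.

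\begin{definition}
\label{def:sync}
A stopping rule is synchronizing if, for all $m$ and all $\epsilon>0$, the
cutting sequences started from $0$ and from $m$ can be coupled, over the same
increments $\xi$, so that with probability at least $1-\epsilon$ they
eventually coincide up to a shift of indices. We write $\mu\to\theta$ if
$\theta=\mu_\tau$ for a synchronizing rule $\tau$.
\end{definition}

This condition concerns the way a sequence of letters is cut into words, and
does not involve the group law. For instance, the operation of~\cite{willis}
consists in stopping after an increment $x$ with probability $\mu'(x)/\mu(x)$.
It is synchronizing, as one sees by using the same coins for both cutting
sequences.

Here is the main result of this section.

\begin{thm}
\label{thm:equal}
Let $\mu_1$ and $\mu_2$ be probability measures on a countable group. Then
$H(\mu_1)=H(\mu_2)$ if and only if there exist probability measures $\theta_1$,
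$\mu$, $\theta_2$ with
\begin{equation*}
  \mu_1\to\theta_1\leftarrow\mu\to\theta_2\leftarrow\mu_2.
\end{equation*}
One can require that $\supp\mu_i$ be contained in $\supp\theta_i$ and in
$\supp\mu$, for $i=1,2$.
\end{thm}

One implication is given by the next lemma.

\begin{lem}
\label{lem:easy}
If $\mu\to\theta$, then $H(\mu)=H(\theta)$.
\end{lem}
\begin{proof}
The inclusion $H(\mu)\subseteq H(\theta)$ is the optional stopping theorem.
Conversely, take $h\in H(\theta)$ and $x\in G$, and let
$X_n=x\xi_1\dotsm\xi_n$. Along the cutting sequence started from $m$, the
process $h(X_{T_j})$ is a bounded martingale. Its limit $\ell_m$ has
expectation $\E h(X_m)$. As $\ell_0$ and $\ell_1$ can be coupled to agree with
probability arbitrarily close to $1$, we get $h(x)=\E h(x\xi_1)$.
\end{proof}

The zigzag in the theorem cannot be shortened, and rules with infinite
expectation cannot be avoided. Both phenomena already occur on $\Z^3$, where
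all measures whose support generates the group have only constant bounded
harmonic functions, by the Choquet--Deny theorem.

\begin{prop}
\label{prop:sharp}
Let $\mu_1$ be a probability measure on $\Z^3$ with finite generating support
and mean $v\neq 0$, and let $\mu_2(x)=\mu_1(-x)$. Consider a finite chain of
measures from $\mu_1$ to $\mu_2$ in which, of any two consecutive terms, one is
obtained from the other by a stopping rule. Then the chain has at least four
links, and one of its rules has infinite expectation.
\end{prop}
\begin{proof}
Call a measure positive (resp.\ negative) if its random walk satisfies $v\cdot
X_n\to+\infty$ (resp.\ $-\infty$) almost surely. Stopping preserves both
properties.

We claim that, if $\lambda_\tau=\mu_1$, then $\lambda$ is positive. The support
of $\lambda$ generates $\Z^3$, hence $1-\operatorname{Re}\hat\lambda(t)\geq
c\abs{t}^2$ on $[-\pi,\pi]^3$ for some $c>0$. The Green function of $\lambda$
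is thus the Fourier transform of the integrable function $1/(1-\hat\lambda)$.
It is finite and tends to $0$ at infinity. It follows that the set $F$ of
points from which the $\lambda$-walk almost surely hits $\supp\mu_1$ (at a time
$\geq 0$) is finite. By the Markov property, the walk started from $0$ stays in
$F$ up to time $\tau$. Hence $\supp\lambda\subseteq F$, and $\E\tau<\infty$ by
transience. By Wald's identity, $\lambda$ has mean $v/\E\tau$, which proves the
claim.

Every neighbor of $\mu_1$ in a chain is therefore positive, and every neighbor
of $\mu_2$ is negative. A positive and a negative measure are neither equal nor
neighbors. So there are at least four links.

For the second assertion, consider the following property: almost surely, for
every $C$, the set $\{n : v\cdot X_n\leq C\}$ has density zero. It holds for
$\mu_1$ and fails for $\mu_2$. Let us check that, if $\E\tau<\infty$, it holds
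for $\lambda$ if and only if it holds for $\lambda_\tau$. The direct
implication follows from $T_j/j\to\E\tau$. Conversely, let $D$ denote the
oscillation of $v\cdot X_n$ over a block. A time with $v\cdot X_n\leq C$ lies
in a block for which either $D>R$, or $v\cdot X_{T_j}\leq C+R$. Blocks of the
first kind cover a set of times of density $\E(\tau 1_{D>R})/\E\tau$, which is
small for large $R$. The indices of the blocks of the second kind have density
zero. As the lengths are independent copies of an integrable variable, these
blocks cover a set of times of density zero.
\end{proof}

The remaining implication of Theorem~\ref{thm:equal} uses the following form of
the mean ergodic theorem, see~\cite{derriennic}. We set
$A_N(\mu)=\frac1N\sum_{j=1}^N\mu^j$.

\begin{lem}
\label{lem:ergodic}
For $f\in\ell^1(G)$, one has
\begin{equation*}
  \lim_{N\to\infty}\norm{fA_N(\mu)}
  =\sup\{\langle f,h\rangle : h\in H(\mu),\ \norm{h}_\infty\leq 1\}.
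\end{equation*}
\end{lem}
\begin{proof}
Write $A_N=A_N(\mu)$. The lower bound comes from $\langle fA_N,h\rangle=\langle
f,h\rangle$. Let $u_N$ be the sign of $fA_N$, and $h_N(g)=\sum_x
u_N(gx)A_N(x)$. Then $\norm{fA_N}=\langle f,h_N\rangle$. As $\norm{\mu
A_N-A_N}\leq 2/N$, every pointwise limit of a subsequence of $h_N$ is harmonic.
This gives the upper bound.
\end{proof}

We will assemble synchronizing rules from rules that almost forget their
starting time in one step. For a rule $\sigma$, let $\pi^m_\sigma$ be the
conditional law, given the whole sequence $\xi$, of the time at which $\sigma$
stops when it is launched at time $m$. A sequence of rules $\sigma_n$ is
\emph{asymptotically invariant} if
\begin{equation}
\label{eq:invariant}
  \E\norm{\pi^m_{\sigma_n}-\pi^0_{\sigma_n}}\to 0\quad\text{for every } m.
\end{equation}

The walks driven by $\mu_1$ and $\mu_2$ may escape to infinity through disjoint
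parts of the group, as in Proposition~\ref{prop:sharp}. The walk in the middle
will imitate them in turn, at alternating scales.

\begin{lem}
\label{lem:middle}
Assume that $H(\mu_1)=H(\mu_2)=H$. There is a probability measure $\mu$, with
$H\subseteq H(\mu)$ and $\supp\mu_1\cup\supp\mu_2\subseteq\supp\mu$, that has
the following property. For $\mu'\in\{\mu_1,\mu_2\}$, there are asymptotically
invariant sequences of rules $\sigma_n$ for $\mu$ and $\sigma'_n$ for $\mu'$
such that
\begin{equation}
\label{eq:match}
  \norm{f\mu_{\sigma_n}-f'\mu'_{\sigma'_n}}\to 0
  \quad\text{whenever } f,f'\in\ell^1(G) \text{ and } f-f'\perp H.
\end{equation}
\end{lem}
\begin{proof}
For $n\geq 1$, let $s_n=1/n!$ and $p_n=s_n-s_{n+1}$. Given probability measures
$\eta_n$, we put
\begin{equation}
\label{eq:mixture}
  \mu=\sum_{n\geq 1}p_n\eta_n,\qquad
  \mu_{<n}=\sum_{k<n}p_k\eta_k,\qquad
  \rho_n=s_n\sum_{j\geq 0}(\mu_{<n})^j.
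\end{equation}
Then $\rho_n$ is a probability measure which only depends on
$\eta_1,\dotsc,\eta_{n-1}$. Using auxiliary randomness, give to an increment
$x$ of the $\mu$-walk the label $k$ with probability $p_k\eta_k(x)/\mu(x)$. Let
$\sigma_n$ be the first time at which a label $\geq n$ appears. The position
just before $\sigma_n$ has law $\rho_n$. The last increment is independent of
it, and its label is $n$ with probability $n/(n+1)$. Hence,
\begin{equation}
\label{eq:record}
  \norm{\mu_{\sigma_n}-\rho_n\eta_n}\leq 2/(n+1).
\end{equation}
If we launch $\sigma_n$ at times $0$ and $m$ with the same labels, it stops at
the same time unless one of the first $m$ labels is $\geq n$. This has
probability at most $ms_n$, so $(\sigma_n)$ is asymptotically invariant.

Let $i(n)=1$ for odd $n$ and $i(n)=2$ for even $n$. We take
$\eta_n=A_{N_n}(\mu_{i(n)})$, with $N_n\geq n$ chosen inductively. The
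functions in $H$ are harmonic for all these measures. In particular,
$H\subseteq H(\mu)$ and $\rho_n-\delta\perp H$. By Lemma~\ref{lem:ergodic}, we
can choose $N_n$ with $\norm{(\rho_n-\delta)\eta_n}\leq 1/n$. Together
with~\eqref{eq:record}, this gives $\norm{\mu_{\sigma_n}-\eta_n}\to 0$.

For $\mu'=\mu_i$, keep only the indices $n$ with $i(n)=i$, and let $\sigma'_n$
be an independent time, uniform in $\{1,\dotsc,N_n\}$. This sequence is
asymptotically invariant, and $\mu'_{\sigma'_n}=\eta_n$. Finally,
$\norm{(f-f')\eta_n}\to 0$ if $f-f'\perp H$, again by Lemma~\ref{lem:ergodic}.
\end{proof}

\begin{lem}
\label{lem:matching}
Let $H\subseteq H(\mu)\cap H(\mu')$. Assume that~\eqref{eq:match} holds for two
asymptotically invariant sequences of rules. Then there exists $\theta$ with
$\mu\to\theta\leftarrow\mu'$, whose support contains $\supp\mu\cap\supp\mu'$.
\end{lem}
\begin{proof}
We describe a rule for $\mu$ by following a particle started from the identity.
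The rule for $\mu'$ is built at the same time, with primed notation. If the
position of the particle on some event has distribution $Q$, and $0\leq q\leq
Q$, to \emph{stop the part $q$} means to stop on this event with probability
$q(x)/Q(x)$, where $x$ is the current position. Each random choice uses its own
independent auxiliary variable.

At stage $0$, the particle walks during an independent geometric time, so that
its position has law $Q_0=\sum_{j\geq 1}2^{-j}\mu^j$. On both sides, we stop
the part $\frac12\min(Q_0,Q'_0)$. This will give the assertion on supports.

Let $r_k$ be the distribution of the position at the end of stage $k$, on the
event that the particle has not been stopped. We will maintain the conditions
\begin{equation}
\label{eq:induction}
  \norm{r_k}=\norm{r'_k}\eqqcolon t_k>0,\qquad r_k-r'_k\perp H,
\end{equation}
which hold for $k=0$. At stage $k\geq 1$, a particle which has not been stopped
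is selected with probability $1-2^{-k}$. If it is not selected, it goes
directly to the next stage. If it is, it walks according to $\sigma_{n_k}$, for
an index $n_k$ to be chosen. The selected particles end with distributions
\begin{equation*}
  Q_k=(1-2^{-k})\,r_{k-1}\mu_{\sigma_{n_k}},\qquad
  Q'_k=(1-2^{-k})\,r'_{k-1}\mu'_{\sigma'_{n_k}}.
\end{equation*}
By~\eqref{eq:match}, we have $\norm{Q_k-Q'_k}\leq 2^{-k}t_{k-1}$ if $n_k$ is
large enough. On both sides, we stop the part $\min(Q_k,Q'_k)$. Then
$r_k-r'_k=2^{-k}(r_{k-1}-r'_{k-1})+Q_k-Q'_k$. By optional stopping,
\eqref{eq:induction} is preserved. Moreover,
\begin{equation}
\label{eq:tk}
  2^{-k}t_{k-1}\leq t_k\leq 2^{1-k}t_{k-1}.
\end{equation}
Since $t_k\to 0$, we obtain two almost surely finite rules. They have the same
stopped distribution $\theta$, as the same part is stopped on both sides at
every stage.

It remains to see that the rules are synchronizing if the $n_k$ grow fast
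enough. We argue for $\mu$; the same requirements are imposed for $\mu'$. Fix
$k\geq 1$, and start the cutting sequence from $m\leq k$. Call a block
\emph{late} if its particle is not stopped before stage $k$. Let $K$ be the
index of the first late block, so that this block ends at time $T_K$. Let $S$
be the time at which its particle enters stage $k$. The variable $S-m$ is
almost surely finite, and its law only depends on the stages before $k$. We can
therefore choose first $L_k$ and then $n_k$ so that
\begin{equation}
\label{eq:choice}
  \Pbb(S-m>L_k)\leq 2^{-k},\qquad
  \sum_{j\leq L_k+k}\E\norm{\pi^j-\pi^0}\leq 2^{-k},
\end{equation}
where $\pi^j$ stands for $\pi^j_{\sigma_{n_k}}$.

Let $W$ be the time at which $\sigma_{n_k}$ stops when it is launched at $S$,
with the auxiliary variable reserved for this purpose in block $K$ (whether or
not the particle is selected). This auxiliary variable is independent of
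$(\xi,S)$. Hence, the law of $W$ given $(\xi,S)$ is $\pi^S$, and
\begin{equation}
\label{eq:sync}
  \E\norm{\Law(T_K\mid\xi)-\pi^0}
  \leq 2\Pbb(T_K\neq W)+2\Pbb(S-m>L_k)+2^{-k}.
\end{equation}
We have $T_K=W$ if the particle of block $K$ is stopped at stage $k$. This
fails with probability $t_k/t_{k-1}\leq 2^{1-k}$. Thus, the right hand side
of~\eqref{eq:sync} is at most $7\cdot 2^{-k}$.

The measure $\pi^0$ does not depend on $m$. Given $\xi$, couple the cutting
sequences started from $0$ and from $m$, each up to the end of its first late
block, so that their endpoints agree with the largest possible probability.
When they agree, continue the two sequences together. This is a coupling by the
strong Markov property given $\xi$, and it fails with probability at most
$7\cdot 2^{-k}$. As $k$ is arbitrary, the rule is synchronizing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
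If there is a zigzag, then $H(\mu_1)=H(\mu_2)$ by Lemma~\ref{lem:easy}.
Conversely, take $\mu$ from Lemma~\ref{lem:middle}, and apply
Lemma~\ref{lem:matching} to $(\mu,\mu_1)$ and to $(\mu,\mu_2)$.
\end{proof}

\section{Equivalent boundaries}
\label{sec:equivalent}

A probability measure $\mu$ is \emph{nondegenerate} if its support generates
$G$ as a semigroup. Its Poisson boundary is then a standard probability
$G$-space $(B,\nu)$, with $\nu$ quasi-invariant, such that the Poisson
transform
\begin{equation*}
  F\longmapsto \Bigl(g\mapsto\int F(gx)\dd\nu(x)\Bigr)
\end{equation*}
is an isometry from $L^\infty(B,\nu)$ onto $H(\mu)$. This characterizes
$(B,\nu)$ up to isomorphism. Two boundaries are equivalent if there is a
$G$-equivariant isomorphism between them which preserves the measure class. For
a finite signed measure $\zeta$ on $B$ and $f\in\ell^1(G)$, we write
$f\zeta=\sum_g f(g)\,g_*\zeta$. With this notation, $\mu\nu=\nu$, and
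Lemma~\ref{lem:ergodic} becomes
\begin{equation}
\label{eq:norm}
  \norm{fA_N(\mu)}\to\norm{f\nu}.
\end{equation}

Synchronizing stopping rules cannot change the harmonic measure, so we need a
more flexible operation. Let $\alpha$ be a probability measure on $G$, and let
$a$ have law $\alpha$ and be independent of $(\xi,U)$. Consider an almost
surely finite stopping time $\tau\geq 0$ for the filtration generated by
$(a,U,\xi_1,\dotsc,\xi_n)$, and a factorization
\begin{equation*}
  a\xi_1\dotsm\xi_\tau=yb
\end{equation*}
which is determined at time $\tau$. We call this a \emph{discretization} of
$\mu$, with offset law $\alpha$ and step law $\theta$, if $(y,b)$ has law
$\theta\otimes\alpha$. This is a regeneration in the sense of~\cite{nummelin},
up to a translation: the walk starts afresh from $y$, with a new offset $b$.

A discretization can be iterated from any state $(T_0,a_0)=(m,a)$ in
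$\N\times\supp\alpha$, by feeding each new offset into the next step. We get a
sequence of states $(T_j,a_j)$, which is a Markov chain given $\xi$, and
elements $y_j$ with
\begin{equation*}
  a_0\,\xi_{m+1}\dotsm\xi_{T_j}=y_1\dotsm y_j\,a_j.
\end{equation*}
If $a_0$ is drawn according to $\alpha$, an immediate induction shows that
$(y_1,\dotsc,y_j,a_j)$ has law $\theta^{\otimes j}\otimes\alpha$.

\begin{definition}
A discretization is synchronizing if, for any two initial states and any
$\epsilon>0$, the two sequences of states can be coupled, over the same
increments $\xi$, so that with probability at least $1-\epsilon$ they
eventually coincide up to a shift of indices. We write $\mu\Rightarrow\theta$
if $\theta$ is the step law of a synchronizing discretization of $\mu$.
\end{definition}

Stopping rules are discretizations with $\alpha=\delta$. If $\alpha$ is the
Dirac mass at $g$ and $\tau=1$, one gets the conjugate of $\mu$ by $g$.

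\begin{thm}
\label{thm:equivalent}
Let $\mu_1$ and $\mu_2$ be nondegenerate probability measures on a countable
group. Their Poisson boundaries are equivalent if and only if there exist
nondegenerate probability measures $\theta_1$, $\mu$, $\theta_2$ with
\begin{equation*}
  \mu_1\Rightarrow\theta_1\Leftarrow\mu\Rightarrow\theta_2\Leftarrow\mu_2.
\end{equation*}
\end{thm}

The existence of such a zigzag is sufficient, by the following lemma.

\begin{lem}
\label{lem:easy2}
Let $\mu$ be nondegenerate, with Poisson boundary $(B,\nu)$. If
$\mu\Rightarrow\theta$ with offset law $\alpha$, then the Poisson transform of
$(B,\alpha\nu)$ is an isometry onto $H(\theta)$.
\end{lem}
\begin{proof}
For $h\in H(\mu)$, let $\Phi h(g)=\sum_a\alpha(a)h(ga)$. By optional stopping,
$\Phi$ is a contraction from $H(\mu)$ to $H(\theta)$. As $\alpha\nu$ is
equivalent to $\nu$, it suffices to construct an inverse of $\Phi$ which is
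also a contraction.

Take $u\in H(\theta)$ and $x\in G$, and let $X_n=x\xi_1\dotsm\xi_n$. When $a_0$
has law $\alpha$, the process $u(gy_1\dotsm y_j)$ is a bounded martingale for
each $g$. Its almost sure convergence persists if we condition on $a_0$. Hence,
$u(X_{T_j}a_j^{-1})$ converges almost surely, for every initial state. By
synchronization, the expectation of the limit does not depend on this state.
Denote it by $\Psi u(x)$. Comparing the states $(0,a)$ and $(1,a)$, we see that
$\Psi u\in H(\mu)$. Clearly, $\Psi$ is a contraction. Computing $\Psi u(ga)$
from the state $(0,a)$, and averaging over $a$, we get
\begin{equation*}
  \Phi\Psi u(g)=\E\lim_j u(gy_1\dotsm y_j)=u(g).
\end{equation*}

Let now $h\in H(\mu)$, and $\ell=\lim h(X_n)$. If $\mu^l(g)>0$, then
\begin{equation*}
  \mu^l(g)\sum_n\E\bigl(h(X_ng)-h(X_n)\bigr)^2
  \leq\sum_n\E\bigl(h(X_{n+l})-h(X_n)\bigr)^2<\infty.
\end{equation*}
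Thus, almost surely, $h(X_ng)\to\ell$ for all $g\in G$. Start from a state
$(0,a)$. Then $T_j\to\infty$, by synchronization with the states $(m,a)$.
Moreover, the law of $a_j$ is at most $\alpha/\alpha(a)$, so these laws are
tight. It follows that
\begin{equation*}
  \Phi h(X_{T_j}a_j^{-1})=\sum_b\alpha(b)h(X_{T_j}a_j^{-1}b)
\end{equation*}
tends to $\ell$ in probability. Therefore, $\Psi\Phi h(x)=\E\ell=h(x)$.
\end{proof}

From now on, $\mu_1$ and $\mu_2$ are nondegenerate, with Poisson boundaries
$(B,\nu_1)$ and $(B,\nu_2)$ where $\nu_1$ and $\nu_2$ are equivalent. Let $M$
be the Banach space of finite signed measures on $B$ which are absolutely
continuous with respect to them. The first two items below are classical; the
second one is the strong approximate transitivity of Jaworski~\cite{jaworski}.

\begin{lem}
\label{lem:boundary}
Let $\zeta$ and $\zeta'$ be probability measures in $M$.
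\begin{enumerate}
\item One has $\norm{A_N(\mu_i)\zeta-\nu_i}\to 0$, for $i=1,2$.
\item The measures $\beta\zeta$, where $\beta$ is a probability measure on $G$,
are dense among the probability measures in $M$.
\item Any $\omega\in M$ can be written as $c\zeta-c'\zeta'$, where
$c,c'\in\ell^1(G)$ are nonnegative and $\norm{c}+\norm{c'}\leq 2\norm{\omega}$.
\end{enumerate}
\end{lem}
\begin{proof}
If $F\in L^\infty(B)$ satisfies $F(x)=\sum_g\mu_i(g)F(gx)$, then the equation
$\mu_i\nu_i=\nu_i$ gives
\begin{equation*}
  \sum_g\mu_i(g)\int(F(gx)-F(x))^2\dd\nu_i(x)=0.
\end{equation*}
So $F$ is $G$-invariant. Its Poisson transform is constant, hence so is $F$. By
the Hahn--Banach theorem, $(\delta-\mu_i)M$ is dense among the elements of $M$
with total mass zero. On this subspace, $A_N(\mu_i)$ therefore tends strongly
to $0$. Applying this to $\zeta-\nu_i$ proves~(1).

By~(1), it is enough to prove~(2) for $\zeta=\nu_1$. The Poisson transform is
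an isometry which preserves positivity and constants. Hence, $\sup_g\int
F\dd g_*\nu_1$ is the essential supremum of $F$, for all $F\in L^\infty(B)$. No
probability measure in $M$ can thus be separated from the closed convex hull of
the measures $g_*\nu_1$.

For~(3), approximate the positive and negative parts of $\omega$ using~(2).
This gives $c_1,c'_1\geq 0$ with $\norm{c_1}+\norm{c'_1}=\norm{\omega}$ and
$\norm{\omega-c_1\zeta+c'_1\zeta'}\leq\norm{\omega}/2$. Repeat with the
remainder, and sum the resulting series.
\end{proof}

We need rules which also produce an offset. A \emph{marked rule} is a stopping
rule $\sigma$ together with a mark $b\in G$, which is a function of
$\xi_1,\dotsc,\xi_\sigma$ and $U$. Its \emph{output} is the pair
$(\xi_1\dotsm\xi_\sigma b^{-1},b)$. For a marked rule, $\pi^m_\sigma$ denotes
the joint law, given $\xi$, of the time at which it stops and of its mark.
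Asymptotic invariance is still defined by~\eqref{eq:invariant}.

\begin{lem}
\label{lem:pattern}
Let $\mu'$ be nondegenerate, and let $\gamma'$ be any probability measure on
$G$. There is an asymptotically invariant sequence of marked rules for $\mu'$,
indexed by $N$, whose output laws are at distance $o(1)$ from
$A_N(\mu')\otimes\gamma'$.
\end{lem}
\begin{proof}
We draw the mark $b$ in advance, according to $\gamma'$. By dominated
convergence, it suffices to treat each value of $b$ separately. Choose a word
$w$ of length $l\geq 1$ in $\supp\mu'$ with product $b$, and let $p>0$ be its
probability. Say that $j\geq 1$ is an occurrence if
$(\xi_{j+1},\dotsc,\xi_{j+l})=w$. Draw a rank uniformly in $\{1,\dotsc,\lceil
pN\rceil\}$, and stop at time $j+l$, where $j$ is the occurrence with this
rank. The output is $(X_j,b)$, with $X_j=\xi_1\dotsm\xi_j$.

Let $I$ be the set of the first $\lceil pN\rceil$ occurrences, and $I'$ the set
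of occurrences in $[1,N]$. The first component of the output has law $\lceil
pN\rceil^{-1}\E\sum_{j\in I}\delta_{X_j}$, while
$A_N(\mu')=(pN)^{-1}\E\sum_{j\in I'}\delta_{X_j}$. One of the sets $I$ and $I'$
contains the other, and the expected size of their difference is $o(N)$ by the
law of large numbers. So these measures are at distance $o(1)$. Finally,
launching the rule at time $m$ replaces at most $m$ elements of $I$, which
proves the asymptotic invariance.
\end{proof}

In the analogue of Lemma~\ref{lem:middle}, the measure on $B$ attached to the
middle walk is not given in advance. It is obtained as a limit.

\begin{lem}
\label{lem:middle2}
There exist a fully supported probability measure $\mu$ on $G$ and a
probability measure $\nu\in M$ with the following property. Let $(\mu',\nu')$
be $(\mu_1,\nu_1)$ or $(\mu_2,\nu_2)$, and let $\gamma,\gamma'$ be probability
measures on $G$. Then there are asymptotically invariant sequences of marked
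rules $\sigma_n$ for $\mu$ and $\sigma'_n$ for $\mu'$, whose output laws are at
distance $o(1)$ from $\kappa_n\otimes\gamma$ and $\kappa'_n\otimes\gamma'$.
Here, $\kappa_n$ and $\kappa'_n$ are probability measures, $\kappa_n$ is fully
supported, and
\begin{equation}
\label{eq:match2}
  \norm{f\kappa_n-f'\kappa'_n}\to 0
  \quad\text{whenever } f,f'\in\ell^1(G)\text{ and } f\nu=f'\nu'.
\end{equation}
\end{lem}
\begin{proof}
We keep the notation $s_n$, $p_n$, $i(n)$ of Lemma~\ref{lem:middle}. Choose
fully supported probability measures $\gamma_n$ such that every probability
measure on $G$ is a limit point of both $(\gamma_{2n})$ and $(\gamma_{2n+1})$.
By Lemma~\ref{lem:boundary}, choose probability measures $\beta_n$ with
$\norm{\beta_n\nu_{i(n)}-\nu_1}\leq 2^{-n}$. Fix also a dense sequence
$(f_j,f'_j)$ in $\ell^1(G)\times\ell^1(G)$. We define $\mu$
by~\eqref{eq:mixture}, with
\begin{equation*}
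  \eta_n=\beta_n\kappa'_n\gamma_n,\qquad \kappa'_n=A_{N_n}(\mu_{i(n)}).
\end{equation*}
Let $\zeta_n=\rho_n\nu_1$. Since $\rho_n$ only depends on the previous choices,
Lemma~\ref{lem:boundary} and~\eqref{eq:norm} allow us to take $N_n\geq n$ so
large that
\begin{gather}
\label{eq:N1}
  \norm{\kappa'_n\gamma_n\zeta_n-\nu_{i(n)}}\leq 2^{-n},\\
\label{eq:N2}
  \norm{(f_j\rho_n\beta_n-f'_j)\kappa'_n}
  \leq\norm{(f_j\rho_n\beta_n-f'_j)\nu_{i(n)}}+2^{-n}\quad\text{for } j\leq n.
\end{gather}

By definition, $(\delta-\mu_{<n})\zeta_n=s_n\nu_1$. Subtracting two consecutive
equations, we get
\begin{equation*}
  (\delta-\mu_{<n+1})(\zeta_n-\zeta_{n+1})=p_n(\nu_1-\eta_n\zeta_n).
\end{equation*}
The inverse of $\delta-\mu_{<n+1}$ has norm $1/s_{n+1}$, and $p_n/s_{n+1}=n$.
Moreover, $\norm{\nu_1-\eta_n\zeta_n}\leq 2^{1-n}$ by~\eqref{eq:N1}. Hence,
$\norm{\zeta_n-\zeta_{n+1}}\leq n2^{1-n}$, and $\zeta_n$ converges to a
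probability measure $\nu\in M$. By the choice of $\beta_n$, we also have
$\rho_n\beta_n\nu_{i(n)}\to\nu$.

Set $\kappa_n=\rho_n\beta_n\kappa'_n$, which is fully supported for $n\geq 2$.
Let $(\mu',\nu')=(\mu_i,\nu_i)$. Along the indices with $i(n)=i$, the
inequality~\eqref{eq:N2} gives
\begin{equation*}
  \limsup_n\norm{f\kappa_n-f'\kappa'_n}\leq\norm{f\nu-f'\nu'},
\end{equation*}
first for the pairs $(f_j,f'_j)$ and then for all pairs by density. This
implies~\eqref{eq:match2}.

Restrict to a subsequence of indices $n\geq 2$ with $i(n)=i$ and
$\gamma_n\to\gamma$. Take for $\sigma'_n$ the rule of Lemma~\ref{lem:pattern}
with $N=N_n$. For $\mu$, use the auxiliary randomness to attach to each
increment a label $k$, as before, and a factorization into three factors which,
given the label, are independent with laws $\beta_k$, $\kappa'_k$ and
$\gamma_k$. Let $\sigma_n$ stop at the first label $\geq n$, the mark being the
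third factor of this increment. As in~\eqref{eq:record}, the output law is
within $2/(n+1)$ of $\kappa_n\otimes\gamma_n$. Asymptotic invariance follows by
using the same labels and factorizations for both launching times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equivalent}]
One implication is Lemma~\ref{lem:easy2}. For the other one, take $(\mu,\nu)$
from Lemma~\ref{lem:middle2}, and let $(\mu',\nu')$ be $(\mu_1,\nu_1)$ or
$(\mu_2,\nu_2)$. We have to find a fully supported $\theta$ with
$\mu\Rightarrow\theta\Leftarrow\mu'$. We proceed by stages, as in
Lemma~\ref{lem:matching}. The new difficulty is that the output has to be an
exact product, whose second factor is the initial distribution. We will absorb
the errors by enlarging this initial distribution, and normalize it only at the
end. We describe the construction for $\mu$, the one for $\mu'$ being the same
with primed notation.

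Let $t_0=1$ and $t_k=2^{-k}t_{k-1}$. At the end of stage $k$, we will have
introduced particles with initial positions distributed according to a finite
measure $\alpha_k$. Those which have been stopped carry a factorization $yb$ of
their position. The positions of the other ones have a distribution $r_k$. We
require the following properties.
\begin{enumerate}
\item[(a)] The pairs $(y,b)$ of the stopped particles have distribution
$\vartheta_k\otimes\alpha_k$, where $\vartheta_k$ has mass $1-t_k$ and is the
same on both sides.
\item[(b)] One has $r_k\nu=r'_k\nu'$.
\end{enumerate}
Counting masses, we see that they imply
$t_k\norm{\alpha_k}=\norm{r_k}=\norm{r'_k}=t_k\norm{\alpha'_k}$.

By Lemma~\ref{lem:boundary}, we can write $-\nu=c\nu-c'\nu'$ with $c,c'\geq 0$.
Normalizing $\delta+c$ and $c'$, we get probability measures with
$\alpha_0\nu=\alpha'_0\nu'$. We start with $r_0=\alpha_0$, $r'_0=\alpha'_0$ and
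$\vartheta_0=0$.

At stage $k\geq 1$, apply Lemma~\ref{lem:middle2} with
$\gamma=\alpha_{k-1}/\norm{\alpha_{k-1}}$ and
$\gamma'=\alpha'_{k-1}/\norm{\alpha'_{k-1}}$. Each particle which has not been
stopped is selected with probability $1-2^{-k}$, and then walks according to
the marked rule $\sigma_{n_k}$. Write its final position as $yb$, where $b$ is
the mark, and let $Q$ be the resulting distribution of $(y,b)$. Define
\begin{equation*}
  \lambda=(1-2^{-k})\,r_{k-1}\kappa_{n_k}/\norm{\alpha_{k-1}},\qquad
  \vartheta_k=\vartheta_{k-1}+\lambda,\qquad \epsilon_k=t_k^2/5.
\end{equation*}
The measure $\lambda$ is fully supported, with mass $t_{k-1}-t_k$, and it is
used on both sides. By~(b) and~\eqref{eq:match2}, if $n_k$ is large enough,
\begin{equation*}
  \norm{Q-\lambda\otimes\alpha_{k-1}}\leq\epsilon_k,\qquad
  \norm{Q'-\lambda\otimes\alpha'_{k-1}}\leq\epsilon_k.
\end{equation*}
We stop the part $\min(Q,\lambda\otimes\alpha_{k-1})$. This leaves an excess
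$E=(Q-\lambda\otimes\alpha_{k-1})^+$, which is not stopped, and a deficit
$D=(Q-\lambda\otimes\alpha_{k-1})^-$. Let $\bar E$ and $\bar D$ be their images
under $(y,b)\mapsto yb$. By Lemma~\ref{lem:boundary}, there are $c,c'\geq 0$,
of total mass at most $4\epsilon_k$, such that
\begin{equation}
\label{eq:balance}
  (\bar E+c)\nu=(\bar E'+c')\nu'.
\end{equation}
We now add new particles, with initial distribution
\begin{equation*}
  d=\sum_{j\geq 0}\vartheta_k^j(\bar D+c),\qquad\text{so that}\quad
  d=\bar D+\vartheta_kd+c\quad\text{and}\quad\norm{d}\leq 5\epsilon_k/t_k=t_k.
\end{equation*}
The parts $\bar D$ and $\vartheta_kd$ are stopped at time $0$, and their
positions are factorized at random so that the pairs $(y,b)$ have distributions
$D$ and $\vartheta_k\otimes d$ respectively. The part $c$ is not stopped, and
enters the next stage. With $\alpha_k=\alpha_{k-1}+d$, the distribution of all
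stopped pairs is
\begin{equation*}
  \vartheta_{k-1}\otimes\alpha_{k-1}+\min(Q,\lambda\otimes\alpha_{k-1})+D
  +\vartheta_k\otimes d=\vartheta_k\otimes\alpha_k.
\end{equation*}
This is~(a). As $r_k=2^{-k}r_{k-1}+\bar E+c$, property~(b) follows
from~\eqref{eq:balance}.

The measures $\vartheta_k$ increase to a fully supported probability measure
$\theta$, and the measures $\alpha_k$ increase to a finite measure $\alpha$,
with $\norm{\alpha}\geq 1$ and $\norm{\alpha-\alpha_{k-1}}\leq 2t_k$. We have
written $\alpha$ as a countable sum of parts. Given an initial position $a$,
assign the particle to one of them, with probability proportional to its mass
at $a$, and follow the instructions for this part. The stopped pairs have
distribution $\theta\otimes\alpha$, which has the same mass as $\alpha$. So the
particle is almost surely stopped, and we have a discretization with offset law
$\alpha/\norm{\alpha}$ and step law $\theta$.

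Let us check that it is synchronizing if the $n_k$ are large enough. Fix $k\geq
1$, and iterate the discretization from $(m,a_0)$, where $m\leq k$ and $a_0$
has law $\alpha/\norm{\alpha}$. Call a particle \emph{old} if it was introduced
before stage $k$. A step is \emph{late} unless its particle is old and is
stopped before stage $k$. A late step is \emph{good} if its particle is old and
is stopped at stage $k$. Let $K$ be the index of the first late step.

By~(a), the steps which are not late send the offset distribution $\alpha$ to
$(1-t_{k-1})\alpha_{k-1}\leq(1-t_{k-1})\alpha$. By induction,
\begin{equation}
\label{eq:domination}
  \Pbb(K>j,\ a_j=a)\leq(1-t_{k-1})^j\alpha(a)/\norm{\alpha}.
\end{equation}
Under $\alpha$, the steps which are late but not good have mass at most
\begin{equation*}
  \norm{\alpha-\alpha_{k-1}}+2^{-k}\norm{r_{k-1}}+\epsilon_k
  \leq 4t_k\norm{\alpha}.
\end{equation*}
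Summing over $j$ with~\eqref{eq:domination}, we find that step $K$ fails to be
good with probability at most $4t_k/t_{k-1}=2^{2-k}$.

If the particle of step $K$ is old, let $S$ be the time at which it enters
stage $k$. Otherwise, set $S=m$. Let $\phi(R)$ be the mass of the old particles
whose stages before $k$ take a total time larger than $R$. This function is
determined by these stages, and tends to $0$. Each $a_j$ has law
$\alpha/\norm{\alpha}$, so~\eqref{eq:domination} gives, for all $J$ and $R$,
\begin{equation*}
  \Pbb(S-m>JR)\leq(1-t_{k-1})^J+J\phi(R).
\end{equation*}
This bound does not involve stage $k$ or the later ones. We can therefore
choose $L_k$ and then $n_k$ so that~\eqref{eq:choice} holds on both sides,
where $\pi^j$ now refers to the marked rule of stage $k$.

Condition finally on $a_0=a$, for some $a\in\supp\alpha$. This multiplies the
above bounds on probabilities by at most $\norm{\alpha}/\alpha(a)$. If step $K$
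is good, then $(T_K,a_K)$ consists of the stopping time and the mark of
$\sigma_{n_k}$ launched at $S$. The argument for~\eqref{eq:sync} gives
\begin{equation*}
  \E\norm{\Law(T_K,a_K\mid\xi)-\pi^0}
  \leq\Bigl(10\frac{\norm{\alpha}}{\alpha(a)}+1\Bigr)2^{-k}.
\end{equation*}
For each initial state $(m,a)$, this tends to $0$ with $k$, and $\pi^0$ does
not depend on the state. The coupling at the end of the proof of
Lemma~\ref{lem:matching} then shows that the discretization is synchronizing.
The same holds for $\mu'$, and the theorem is proved.
\end{proof}

Both theorems extend to countable families. If measures $\mu_1,\mu_2,\dotsc$
all have the same bounded harmonic functions, there is a single measure $\mu$
such that $\mu_i\to\theta_i\leftarrow\mu$ for all $i$, for suitable $\theta_i$.
If they are nondegenerate with equivalent boundaries, the same is true with
$\Rightarrow$ in place of $\to$. It suffices to let $i(n)$ take every value
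infinitely often in Lemmas~\ref{lem:middle} and~\ref{lem:middle2}, and, in the
latter, to let the $\gamma_n$ with a given value of $i(n)$ accumulate at every
probability measure. The rest of the argument deals with one pair $(\mu,\mu_i)$
at a time.

\end{document}
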